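\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\size}{size}
\DeclareMathOperator{\Cov}{Cov}

\title{Activated Random Walks: power-law bounds\\ for avalanches in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two-sided power-law bounds for the stationary avalanches of
driven-dissipative Activated Random Walks in the plane. For every sleep rate in
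$(0,\infty)$, and uniformly over finite subsets of $\Z^2$, an avalanche reaches
distance $r$ with probability at most $Cr^{-1/10}$. Away from the boundary, this
probability is at least $cr^{-2}$. Similar bounds hold for the area and the
size. The proof rests on an exact identity, which expresses the Laplacian of an
avalanche observable with respect to its source in terms of two successive
avalanches.

\medskip\noindent
\textbf{Keywords:} Activated Random Walks; self-organized criticality;
avalanches; power laws.

\noindent\textbf{MSC:} 60K35; 82C22; 82C27.
\end{abstract}

\section{Introduction}

Bak, Tang and Wiesenfeld~\cite{BTW} proposed that a slowly driven dissipative
system can settle, with no parameter being tuned, in a state where small
perturbations cause avalanches with a power-law distribution. They called this
\emph{self-organized criticality}. Three particle systems have been central to
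its mathematical study: the Abelian Sandpile, the Stochastic Sandpile Model
(SSM), which goes back to Manna~\cite{M}, and Activated Random Walks (ARW). The
last two are believed to have the same critical exponents~\cite{DRS}.

In ARW, active particles perform independent simple random walks with jump
rate~$1$. An active particle which is alone on its site falls asleep at
rate~$\lambda$, and then stays put until another particle arrives and wakes it.
In the driven-dissipative version, the particles live in a finite set $V$ and
are removed when they leave it. Each time all particles are asleep, one active
particle is added. The activity which follows is an \emph{avalanche}. We refer
to~\cite{R,LS} for surveys.

Much of the recent work on these chains concerns the stationary density. Levine
and Liang~\cite{LL} found an exact sampling procedure for ARW. Campailla and
Forien~\cite{CF} found one for the SSM, and computed the stationary density of
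that model on the complete graph. For ARW in dimension one, Hoffman, Johnson and
Junge~\cite{HJJ} identified the limiting stationary density with the critical
density of the infinite system.

Far less is known about the power laws which motivated these models. For ARW on
an interval, an avalanche started at the centre reaches distance $r$ with
probability at least $1/r$~\cite{HJJM}. This was improved to $\omega(1/r)$ at
superlogarithmic scales in~\cite{JJM}. Lower bounds of this kind come from
conservation of mass. Upper bounds cannot come from it alone, since mass is also
conserved when $\lambda=0$ or $\lambda=\infty$, and then every stationary
avalanche reaches the boundary. For the Abelian Sandpile, the bijection with
spanning trees gives polynomial upper bounds in dimensions
$d\geq3$~\cite{BHJ,H20,LLS}. In the plane, Bou-Rabee~\cite{B} recently proved
that its avalanches are finite, with a tail bound $C(\log r)^{-a}$ for the
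radius.

The main result of this article, Theorem~\ref{thm-main}, is that in the plane
the tails of the radius, the area and the size of a stationary ARW avalanche lie
between two powers. This holds for every sleep rate in $(0,\infty)$, with
exponents that do not depend on it. The upper bounds are the substance of the
theorem, and we know of no earlier polynomial upper bound for this model. The
main tool is an identity for the stationary chain, Theorem~\ref{thm-identity},
which lets us apply potential theory to the position of the added particle.

\section{Definitions and main results}

We fix $\lambda\in(0,\infty)$ and set $q=\lambda/(1+\lambda)$. The constants
$c,C\in(0,\infty)$ may change from line to line. They depend only on $\lambda$,
as does the meaning of ``large enough''. We write $\N=\{0,1,\dots\}$ and
$B(x,r)=\{z\in\Z^2:|z-x|<r\}$, where $|\cdot|$ is the Euclidean norm. For a
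function $f$ on $\Z^2$, we let $Pf(x)=\frac14\sum_{z\sim x}f(z)$.

\subsection{The driven-dissipative Markov chain and its avalanches}

Let $V\subset\Z^2$ be finite and nonempty. A stable configuration is an element
$\eta\in\{0,1\}^V$, where $1$ stands for a sleeping particle. Given
$m:V\to\N$, add $m(z)$ active particles at each site $z$, and run the dynamics
until all the particles left in $V$ are asleep. We call $\eta_m$ the final
configuration. A \emph{visit} to $z\in V$ is the arrival of a particle at $z$,
by addition or by a jump. The \emph{odometer} $u_m(z)$ is the number of visits
to $z$, and $u_m=0$ outside $V$.

The driven-dissipative chain moves from $\eta$ to $\eta_{\delta_x}$, with $x$
uniform in $V$. Its stationary distribution $\pi_V$ has the following two
properties~\cite[Theorem~1 and its proof]{LL}.
\begin{itemize}
\item \emph{Exact sampling.} If $m\geq1$ on $V$, then $\eta_m$ has law $\pi_V$
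for every $\eta$.
\item \emph{Stationarity.} If $\eta$ has law $\pi_V$, then so does $\eta_m$ for
every $m$.
\end{itemize}

Unless stated otherwise, $\eta$ has law $\pi_V$. For $x\in V$ we write
$(u^x,\eta^x)=(u_{\delta_x},\eta_{\delta_x})$, and for $x\notin V$ we set
$(u^x,\eta^x)=(0,\eta)$. Let $W^x=\{z:u^x(z)\geq1\}$. For $x\in V$, define
\[
\rad(x)=\max_{z\in W^x}|z-x|,\qquad
\area(x)=|W^x|,\qquad
\size(x)=\sum_z u^x(z).
\]

\subsection{Power-law bounds in the plane}

\begin{theorem}\label{thm-main}
For every $\lambda\in(0,\infty)$ there exist $c,C>0$ such that, for every finite
$V\subset\Z^2$, every $x\in V$ and every $r\geq1$,
\begin{equation}\label{eq-upper}
\PP\big(\rad(x)\geq r\big)\leq Cr^{-1/10},\qquad
\PP\big(\area(x)\geq r\big)\leq\PP\big(\size(x)\geq r\big)\leq Cr^{-1/21}.
\end{equation}
If $B(x,r+1)\subset V$, then each of these three probabilities is at least
$cr^{-2}$.
\end{theorem}

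In the stationary state, an avalanche expels one particle on average. The
theorem shows that this mass leaves in rare and large bursts. Since the bounds
are uniform in $V$, they also pass to infinite volume.

\begin{corollary}\label{cor}
\begin{enumerate}
\item[(i)] For $V=\{1,\dots,L\}^2$, a step of the stationary chain expels a
particle with probability at most $CL^{-1/10}$.
\item[(ii)] Let $\eta$ be distributed according to any subsequential weak limit
of $\pi_V$ as $V\uparrow\Z^2$. Then the avalanche started at the origin is
almost surely finite, and
$cr^{-2}\leq\PP(\rad(0)\geq r)\leq Cr^{-1/10}$ for all $r\geq1$.
\end{enumerate}
\end{corollary}

\subsection{Visit dynamics}\label{sec-visits}

We use a version of the site-wise construction in which a site is updated once
per visit. For $z\in V$, let $(\xi_{z,i})_{i\geq1}$ be Bernoulli variables with
parameter $q$, which we call \emph{bits}, and let $(I_{z,j})_{j\geq1}$ be
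uniform neighbours of $z$ in $\Z^2$. These instructions are independent of each
other and of $\eta$. Put $\xi_{z,0}=\eta(z)$. After $i$ visits, the site $z$
holds $\xi_{z,i}$ sleeping particles and has emitted
\[
e_z(i)=i+\eta(z)-\xi_{z,i}
\]
particles, the $j$-th of which went to $I_{z,j}$. The function $e_z$ is
nondecreasing, and $e_z(0)=0$.

\begin{lemma}\label{lem-visits}
The model can be constructed so that, for every $m$, the odometer $u_m$ is the
least solution $u:V\to\N$ of
\begin{equation}\label{eq-odometer}
u(z)=m(z)+\sum_{y\in V}\#\big\{1\leq j\leq e_y(u(y)):I_{y,j}=z\big\},
\qquad z\in V,
\end{equation}
and $\eta_m(z)=\xi_{z,u_m(z)}$.
\end{lemma}

\begin{proof}
Take the usual stacks of jump and sleep instructions~\cite{R}. Let $I_{z,j}$ be
the target of the $j$-th jump instruction at $z$. For $j\geq0$, let
$\beta_{z,j}$ indicate that some sleep instruction at $z$ is preceded by exactly
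$j$ jump instructions. These are independent Bernoulli variables with parameter
$q$, independent of the targets. Set $\xi_{z,i}=\beta_{z,\eta(z)+i-1}$ for
$i\geq1$.

Suppose that $z$ has received $i\geq1$ visits, and let $n=\eta(z)+i$. Then at
most $n-\beta_{z,n-1}=e_z(i)$ legal jumps have been made from $z$, with equality
if $z$ is stable. So the final numbers of visits solve~\eqref{eq-odometer}. By
induction along the toppling sequence, they are bounded by any other solution.
\end{proof}

If $z$ is occupied in a stable configuration, to \emph{kick} $z$ is to remove
its particle, add an active particle at a uniform neighbour of $z$, and
stabilise. The particle is lost if this neighbour is not in $V$.

The right-hand side of~\eqref{eq-odometer} is nondecreasing in $u$. The least
solution is therefore reached by iteration from $0$, and the iteration reads
only the instructions that it uses. This gives the following properties.
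\begin{itemize}
\item \emph{Monotonicity.} The least solution lies below every $u$ which
satisfies~\eqref{eq-odometer} with $\geq$ in place of $=$. It is nondecreasing
in $m$ and in the functions $e_z$. In particular, it is nonincreasing in each
bit.
\item \emph{Abelian property.} Given $\eta$ and the instructions used by $u_m$,
the pair $(u_{m+m'}-u_m,\eta_{m+m'})$ is distributed as the odometer and the
final configuration obtained by adding $m'$ to $\eta_m$.
\item \emph{Kicks.} Suppose that a stabilisation ends with $z$ occupied, after
$i\geq0$ visits to $z$. Increasing the single value $e_z(i)$ by one amounts to
following this stabilisation by a kick at $z$, performed with the unused
instructions.
\end{itemize}
For the last property, note that $e_z(i+1)\geq e_z(i)+1$ when $z$ is occupied,
so the modified function is still nondecreasing. The extra particle is emitted
at once instead of at the next visit.

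\subsection{The two-avalanche identity}

Fix $x\in V$. Starting from $\eta$, add a particle at a uniform neighbour of $x$
in $\Z^2$, and let $(u_1,\eta_1)$ be the resulting odometer and configuration.
Let
\[
\mathcal N_x=\{\eta(x)=1,\ u_1(x)=0\}.
\]
On this event $x$ is still occupied in $\eta_1$. We then kick $x$, and call
$(u_2,\eta_2)$ the odometer and the final configuration of this second
avalanche.

\begin{theorem}\label{thm-identity}
For every $x\in V$ and every bounded $F:\N^V\times\{0,1\}^V\to\mathbb R$,
\begin{multline}\label{eq-identity}
\EE F(u^x-\delta_x,\eta^x)-\frac14\sum_{z\sim x}\EE F(u^z,\eta^z)\\
=(1-q)\,\EE\Big[\one_{\mathcal N_x}
\big\{F(u_1+u_2,\eta_2)-F(u_1,\eta_1)-F(u_2,\eta_2)+F(0,\eta_1)\big\}\Big].
\end{multline}
\end{theorem}

\subsection{Outline of the paper}

Theorem~\ref{thm-identity} is proved in Section~\ref{sec-identity}. In
Section~\ref{sec-rw} we use it to compare avalanches with random walks, and
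Section~\ref{sec-local} contains three local estimates. Let
\[
\Theta(r)=\max_{x\in V}\PP\big(\rad(x)\geq r\big).
\]
The core of the paper is the following statement, proved in
Section~\ref{sec-core}.

\begin{proposition}\label{prop-core}
For $R$ large enough, if $\Theta(R^{10})\leq1/R$, then
$\PP(w\in W^{x_0})\leq R^{-0.101}$ for all $x_0,w\in V$ with $|x_0-w|=R$.
\end{proposition}

In Section~\ref{sec-end} we deduce Theorem~\ref{thm-main} by an induction which
runs from the diameter of $V$ down to smaller scales.

Here is the idea behind the proposition. Suppose that avalanches often reach the
distant site $w$. By stationarity, after an avalanche from a site $y$ has
reached $w$, a few more particles at $y$ are likely to reach $w$ again. The
identity allows us to move the source of the first avalanche from $y$ to another
site $x$, keeping the requirement that it visits $y$, at the cost of a
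logarithm. Hence a short sequence of avalanches from $x$ leaves behind many
sites from which $w$ is easily reached. We turn these sites into bits which are
pivotal for the number of visits to $w$. There are then too many pivotal bits,
because a bounded monotone function of $n$ independent bits has total influence
$O(\sqrt n)$.

This last bound is the fluctuation estimate behind the argument of Aizenman,
Kesten and Newman~\cite{AKN}. Hutchcroft~\cite{H21} played an estimate of this
type against a lower bound on a two-arm event to obtain power-law bounds in
percolation. Such lower bounds usually rest on the Harris inequality. Here that
role is taken by Theorem~\ref{thm-identity}.

\section{Comments and perspectives}

\subsection{The Stochastic Sandpile Model}
Campailla and Forien~\cite{CF} describe the SSM in terms of active and sleeping
particles. In their description, a particle which lands on a site falls asleep
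if there is no sleeping particle there, and otherwise both become active. So the
SSM also obeys~\eqref{eq-odometer}, with alternating bits
$\xi_{z,i}=1-\xi_{z,i-1}$ in place of independent ones. Our proof does not cover
that model. Independence of the bits is used both in
Theorem~\ref{thm-identity} and in the bound on the total influence.

\subsection{The values of the exponents}
Our exponents are not sharp, and we do not prove that exact exponents exist.
Simulations of the SSM~\cite{HPC} suggest tail exponents close to $0.75$ for the
radius and $0.27$ for the size.

\subsection{Higher dimensions}
The proof of Theorem~\ref{thm-identity} works on any finite connected graph with
a sink. The dimension enters mainly through the fact that a planar walk hits a
point at distance $r$, before travelling much further, with probability of order
$1/\log r$. This is what makes a few avalanches visit the same site many times.

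\section{Proof of Theorem~\ref{thm-identity}: the two-avalanche identity}
\label{sec-identity}

We couple the addition at $x$ with the addition at a uniform neighbour of $x$.
The function $u^x-\delta_x$ is the least solution of~\eqref{eq-odometer} with
$m=0$ and with $e_x$ replaced by
\[
e^+(i)=e_x(i+1)=i+1+\eta(x)-\xi_{x,i+1}.
\]
To construct $(u_1,\eta_1)$, add the particle at $I_{x,1}$, and use the
instructions $(\xi_{x,i+1})_{i\geq1}$ and $(I_{x,j+1})_{j\geq1}$ at $x$. At the
other sites use the original instructions. Then $u_1$ is the least solution
of~\eqref{eq-odometer} with $m=0$ and with $e_x$ replaced by
\[
\tilde e(0)=1,\qquad \tilde e(i)=e^+(i)\quad(i\geq1).
\]
This construction does not involve the bit $\zeta=\xi_{x,1}$. The functions
$\tilde e$ and $e^+$ can differ only at $0$, where $e^+(0)=1+\eta(x)-\zeta$.
There are three cases.
\begin{itemize}
\item If $\zeta=\eta(x)$, then $e^+=\tilde e$ and
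$(u^x-\delta_x,\eta^x)=(u_1,\eta_1)$.
\item If $\eta(x)=0$ and $\zeta=1$, then
$(u^x-\delta_x,\eta^x)=(0,\eta+\delta_x)$.
\item If $\eta(x)=1$ and $\zeta=0$, then $e^+(0)=2$, so $u^x-\delta_x\geq u_1$.
When $u_1(x)\geq1$, the function $u_1$ also solves the equation with $e^+$, and
$(u^x-\delta_x,\eta^x)=(u_1,\eta_1)$. When $u_1(x)=0$, passing from $\tilde e$
to $e^+$ is a kick at $x$, and $(u^x-\delta_x,\eta^x)=(u_1+u_2,\eta_2)$.
\end{itemize}
We record for later use that, for any fixed $\eta$,
\begin{equation}\label{eq-occupied}
\eta(x)=1\quad\Longrightarrow\quad u^x\geq u_1 .
\end{equation}
Averaging over $\zeta$, we find that the left-hand side of~\eqref{eq-identity}
equals
\begin{equation}\label{eq-two-terms}
q\,\EE\Big[\one_{\{\eta(x)=0\}}\big\{F(0,\eta+\delta_x)-F(u_1,\eta_1)\big\}\Big]
+(1-q)\,\EE\Big[\one_{\mathcal N_x}
\big\{F(u_1+u_2,\eta_2)-F(u_1,\eta_1)\big\}\Big].
\end{equation}

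Define two measures on $\Sigma_x=\{\sigma\in\{0,1\}^V:\sigma(x)=1\}$ by
\[
\nu(\sigma)=q\,\pi_V(\sigma-\delta_x),\qquad
\nu'(\sigma)=(1-q)\,\PP(\mathcal N_x,\ \eta_1=\sigma).
\]
We claim that $\nu=\nu'$. Let $Q(\sigma,\cdot)$ be the law of the configuration
obtained by kicking $x$ in $\sigma$. On the event $\{\eta(x)=0\}$, the pair
$(u_1,\eta_1)$ is the result of kicking $x$ in $\eta+\delta_x$. Take $F$ to
depend only on the configuration. Then the left-hand side
of~\eqref{eq-identity} vanishes by stationarity, and~\eqref{eq-two-terms} shows
that $\gamma=\nu-\nu'$ satisfies $\gamma=\gamma Q$. Hence
\[
\sum_{\sigma\in\Sigma_x}|\gamma(\sigma)|
\leq\sum_{\sigma\in\Sigma_x}|\gamma(\sigma)|\,Q(\sigma,\Sigma_x).
\]
With positive probability, the kicked particle leaves $V$ along a straight line
and each site on its way keeps its occupation. Then $x$ stays empty. So
$Q(\sigma,\Sigma_x)<1$ for every $\sigma$, which forces $\gamma=0$.

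Since $\nu=\nu'$, the first term in~\eqref{eq-two-terms} equals
$(1-q)\EE[\one_{\mathcal N_x}\{F(0,\eta_1)-F(u_2,\eta_2)\}]$. This
proves~\eqref{eq-identity}. \qed

\section{Comparison with the simple random walk}\label{sec-rw}

Let $\mathbf P_x$ and $\mathbf E_x$ refer to a simple random walk $(X_t)$ on
$\Z^2$ started at $x$. For a finite set $U$, let $\tau_U$ be the exit time from
$U$ and $G_U$ the Green function of the walk killed at that time. Every function
$f$ satisfies
\begin{equation}\label{eq-stopping}
f(x)=\mathbf E_xf(X_{\tau_U})+\sum_{z\in U}G_U(x,z)\,(f-Pf)(z).
\end{equation}
We use the following standard estimates~\cite[Chapter~6]{LaLi}, for $U=B(x,n)$
and $n$ large enough.
\begin{itemize}
\item[(R1)] We have $G_U\leq C\log n$ and $\sum_zG_U(y,z)\leq Cn^2$ for all $y$.
If $|z-x|\leq n/2$, then $G_U(x,z)\geq c$.
\item[(R2)] We have $\mathbf P_x(X_{\tau_U}=z)\leq C/n$ for all $z$. If $h\geq0$
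is harmonic in $U$, then $h\geq c\,h(x)$ on $B(x,n/2)$.
\end{itemize}
Dividing by diagonal values of the Green function, we deduce from (R1):
\begin{itemize}
\item[(R3)] If $|y-z|\leq n/2$, the walk from $y$ hits $z$ before leaving
$B(z,n)$ with probability at least $c/\log n$. If also $y\neq z$, it does so
before returning to $y$ with probability at least $c/\log^2n$.
\end{itemize}

\subsection{Two upper bounds}

\begin{lemma}\label{lem-rw}
Let $U\subset\Z^2$ be finite, $\Gamma\subset U$ and $x,z\in U$. Then
\begin{align}
\EE\big[u^x(z)\one_{\{W^x\subset U\}}\big]&\leq G_U(x,z),\label{eq-green}\\
\PP\big(W^x\not\subset U,\ W^x\cap\Gamma=\emptyset\big)
&\leq\mathbf P_x(\text{the walk leaves $U$ before hitting $\Gamma$}).
\label{eq-avoid}
\end{align}
\end{lemma}

\begin{proof}
Suppose that $F$ depends only on the odometer, $F(0)=0$ and
$F(v+v')\leq F(v)+F(v')$. Then the right-hand side of~\eqref{eq-identity} is
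nonpositive. We apply this twice, writing $g(y)=\EE F(u^y)$. In both cases
$g\geq0$ and $g=0$ outside $V$, so that $g\leq Pg$ outside $V$.

First take $F(v)=\min(v(z),n)\one_{\{\operatorname{supp}v\subset U\}}$. For
$y\in U\cap V$ we have $F(u^y)\leq F(u^y-\delta_y)+\one_{\{y=z\}}$. So
$g-Pg\leq\delta_z$ on $U$, and $g=0$ outside $U$. Now use~\eqref{eq-stopping}
and let $n\to\infty$.

Next let $F(v)$ indicate that the support of $v$ avoids $\Gamma$ and is not
contained in $U$. Then $g\leq Pg$ on $U\setminus\Gamma$, while $g=0$ on $\Gamma$
and $g\leq1$ everywhere. Use~\eqref{eq-stopping} in $U\setminus\Gamma$.
\end{proof}

\subsection{Moving the source of an avalanche}

Fix $w\in V$ and set
\begin{equation}\label{eq-def-M}
M(x)=\PP(w\in W^x),\qquad \mu(x)=PM(x)-M(x).
\end{equation}
Theorem~\ref{thm-identity} with $F(v,\sigma)=\one_{\{v(w)\geq1\}}$ gives
\begin{equation}\label{eq-mu}
\mu(x)=(1-q)\,\PP\big(\mathcal N_x,\ u_1(w)\geq1,\ u_2(w)\geq1\big),
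\qquad x\in V\setminus\{w\}.
\end{equation}
Since $M=0$ outside $V$, we have $\mu\geq0$ on all of $\Z^2\setminus\{w\}$.

Let $y\in V\setminus\{w\}$ and $k\geq1$. Let $b(\sigma)$ be the probability that
$w$ is visited when $k$ particles are added at $y$ to the stable configuration
$\sigma$. Define
\[
D_y(x)=\EE\big[\one_{\{w\in W^x,\ y\in W^x\}}\,b(\eta^x)\big].
\]

\begin{lemma}\label{lem-move}
We have $D_y(y)\geq M(y)-1/k$, and
\[
D_y-PD_y\geq-\mu\qquad\text{on }\Z^2\setminus\{w,y\}.
\]
\end{lemma}

\begin{proof}
Add particles at $y$ one at a time. Consider the event that the $t$-th avalanche
visits $w$ and the next $k$ do not. By stationarity its probability is
$M(y)-D_y(y)$. These events are disjoint for $t=1,\dots,k$, which gives the
first claim.

If $x\notin V$, then $D_y(x)=0$ and $PD_y(x)\leq PM(x)=\mu(x)$. For
$x\in V\setminus\{w,y\}$, apply Theorem~\ref{thm-identity} to
\[
F(v,\sigma)=\one_{\{v(w)\geq1,\ v(y)\geq1\}}\,b(\sigma).
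\]
The left-hand side is $D_y(x)-PD_y(x)$. Call $Z$ the quantity in braces on the
right-hand side.

If $u_1(w)=0$ or $u_1(y)=0$, then $Z=F(u_1+u_2,\eta_2)-F(u_2,\eta_2)\geq0$.
Otherwise,
\[
Z\geq b(\eta_2)\one_{\{u_2(w)=0\}}-b(\eta_1).
\]
Condition on the first avalanche. The conditional expectation of
$\one_{\{u_2(w)\geq1\}}+b(\eta_2)\one_{\{u_2(w)=0\}}$ is the probability that
$w$ is visited when, starting from $\eta_1$, we kick $x$ and then add $k$
particles at $y$. The kick only increases $e_x(0)$. By monotonicity, this
probability is at least $b(\eta_1)$. We conclude that
\[
\EE[\one_{\mathcal N_x}Z]\geq
-\PP\big(\mathcal N_x,\ u_1(w)\geq1,\ u_2(w)\geq1\big),
\]
and~\eqref{eq-mu} completes the proof.
\end{proof}

\subsection{From additions to kicks}

For a stable configuration $\sigma$, let $a(\sigma,y)$ be the probability that
adding one particle at $y$ causes a visit to $w$, with $a(\sigma,y)=0$ for
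$y\notin V$. If $\sigma(z)=1$, let $\kappa(\sigma,z)$ be the probability that
kicking $z$ causes a visit to $w$.

\begin{lemma}\label{lem-kick}
Let $\ell$ be large enough and $B(y,3\ell)\subset V\setminus\{w\}$. If $\sigma$
has an empty site in $B(y,\ell)$, then
\[
\sum_{z\in B(y,3\ell):\ \sigma(z)=0}\kappa(\sigma+\delta_z,z)
\geq\frac{c}{\log^2\ell}\,a(\sigma,y).
\]
\end{lemma}

\begin{proof}
Write $a=a(\sigma,\cdot)$. If $\sigma(y)=0$, then
$a(y)=(1-q)\kappa(\sigma+\delta_y,y)$ and we are done. Suppose that
$\sigma(y)=1$. At an empty site $z$ we have $\kappa(\sigma+\delta_z,z)=Pa(z)$.
At an occupied site we have $a\geq Pa$, by~\eqref{eq-occupied}. So
$\kappa(\sigma+\delta_z,z)\geq a(y)\,p_z$, where $p_z$ is the probability that
the walk from $z$ reaches $y$ with all its intermediate positions at occupied
sites of $B(y,3\ell)\setminus\{y\}$.

By reversing paths, $\sum_zp_z$ is the probability that the walk from $y$ hits
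an empty site of $B(y,3\ell)$ before it leaves this ball or returns to $y$. This
is at least $c/\log^2\ell$, by (R3) applied with $n=2\ell$ to an empty site of
$B(y,\ell)$.
\end{proof}

\section{Three local estimates}\label{sec-local}

In this section and the next, $R$ is large enough, $\ell=\log^2R$, and we assume
that
\begin{equation}\label{eq-hyp}
\Theta(R^{10})\leq1/R .
\end{equation}

\subsection{The odometer is not too large}

\begin{lemma}\label{lem-tail}
For every $m$, every $z\in V$ and $1\leq n\leq R$, writing $|m|=\sum_xm(x)$, we
have
\[
\PP\big(u_m(z)\geq n\big)\leq\frac{C|m|\log R}{n}.
\]
\end{lemma}

\begin{proof}
The odometer $u_m$ is the sum of the odometers of $|m|$ stationary avalanches.
With probability at least $1-|m|/R$, each of them has radius less than $R^{10}$.
By~\eqref{eq-green} and (R1), the expectation of $u_m(z)$ on this event is at
most $C|m|\log R$. Apply Markov's inequality.
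\end{proof}

\subsection{Small balls contain empty sites}

We need the following bound, proved in Appendix~\ref{sec-appendix}.

\begin{lemma}\label{lem-full}
For every finite $B\subset\Z^2$, we have
$\pi_B(\eta\equiv1)\leq e^{-c|B|}$.
\end{lemma}

We transfer it to a ball inside $V$ by a union bound over the particles which
enter the ball. This device is used in dimension one in~\cite{JJM}.

\begin{lemma}\label{lem-empty}
If $B=B(y,\ell)\subset V$, then $\pi_V(\eta\equiv1\text{ on }B)\leq R^{-1/2}$.
\end{lemma}

\begin{proof}
Let $m=\one_B$, so that $\eta_m$ has law $\pi_V$. By Lemma~\ref{lem-tail}, we
have $u_m<R$ on $B$ except with probability $C\ell^4(\log R)/R$.

For $z\in B$, let $m'(z)$ be the number of jumps from $V\setminus B$ to $z$. The
restriction of $u_m$ to $B$ solves~\eqref{eq-odometer} in the domain $B$, with
input $\one_B+m'$. It is the least solution. Indeed, a smaller one, extended by
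$u_m$ outside $B$, would satisfy~\eqref{eq-odometer} in $V$ with $\geq$ in place
of $=$. So $\eta_m$ agrees on $B$ with the result of adding $\one_B+m'$ to
$\eta|_B$ in the domain $B$.

For each deterministic $m'$, this result has law $\pi_B$ by exact sampling. The
function $m'$ is supported on the inner boundary of $B$. When $u_m<R$ on $B$, it
therefore takes one of at most $R^{C\ell}$ values. The probability in the
statement is thus at most $C\ell^4(\log R)/R+R^{C\ell}e^{-c\ell^2}$, which is
less than $R^{-1/2}$.
\end{proof}

\subsection{Repeated visits spread to nearby sites}

\begin{lemma}\label{lem-spread}
Let $B(y,7\ell)\subset V$. With probability at least $1-1/R$, the following
holds for every $m$. If $u_m(y)\geq\log^{20}R$, then $u_m\geq u_m(y)/\log R$ on
$B(y,3\ell)$.
\end{lemma}

\begin{proof}
Let $L=\log^4R$. Consider the event that, for all $z\in B(y,7\ell)$, all
$z'\sim z$ and all $n\geq0$,
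\[
\#\{1\leq j\leq n:I_{z,j}=z'\}\geq n/4-(n+L)^{2/3}.
\]
By Hoeffding's inequality, it fails with probability at most
$C\ell^2\sum_{n\geq1}e^{-2(n+L)^{1/3}}\leq1/R$. Assume that it holds, and let
$v=u_m+1+L$. Since $|e_z(i)-i|\leq1$, equation~\eqref{eq-odometer} and Jensen's
inequality give, on $B(y,6\ell)$,
\[
v\geq Pv-1-4P(v^{2/3})\geq Pv-5(Pv)^{2/3}\geq\big((Pv)^{1/3}-5\big)^3 .
\]
The last step uses $Pv\geq L\geq125$. So $f=v^{1/3}$ satisfies $f\geq Pf-5$ on
$B(y,6\ell)$. Apply~\eqref{eq-stopping} in $B(y,6\ell)\setminus\{y\}$, together
with (R1) and (R3). For $z\in B(y,3\ell)$ we get
\[
f(z)\geq\frac{c\,f(y)}{\log\ell}-C\ell^2 .
\]
If $u_m(y)\geq\log^{20}R$, then $f(y)\geq\log^6R$ and the last term is
negligible. Hence $u_m(z)\geq c\,u_m(y)/\log^3\ell-1-L\geq u_m(y)/\log R$.
\end{proof}

\section{Proof of Proposition~\ref{prop-core}: a distant site is rarely visited}
\label{sec-core}

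We keep the notation $M,\mu,D_y,a,\kappa$ of Section~\ref{sec-rw}, and set
\begin{gather*}
\theta=R^{-0.101},\qquad \rho=R^{0.87},\\
k=\lceil R^{0.102}\rceil,\qquad K=\lceil R^{0.21}\rceil,\qquad
T=\lceil R^{0.32}\rceil,\qquad N=\lceil R^{0.43}\rceil .
\end{gather*}
We suppose that $M(x_0)>\theta$ and derive a contradiction.

\subsection{A ball in which the hitting probability is almost harmonic}

\begin{lemma}\label{lem-ball}
There is a site $x$ such that $B(x,2\rho)\subset V\setminus\{w\}$ and
\[
D_y(x)\geq\frac{c\,\theta}{\log R}\qquad\text{for every }y\in B(x,\rho).
\]
\end{lemma}

\begin{proof}
On $B(x_0,R)$ we have $\mu\geq0$. Apply~\eqref{eq-stopping} to $M$ in this ball.
Since $0\leq M\leq1$, (R1) gives
\begin{equation}\label{eq-mass}
\sum_{z\in B(x_0,R/2)}\mu(z)\leq C.
\end{equation}
For each integer $j\in[R/8,R/4-1]$, subharmonicity and (R2) give
\[
\theta\leq M(x_0)\leq\frac Cj\sum_{j\leq|z-x_0|<j+1}M(z).
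\]
Summing over $j$, we get $\sum_{z\in B(x_0,R/4)}M(z)\geq c\,\theta R^2$. As
$M\leq1$, there is $c_1>0$ such that the set
$S=\{z\in B(x_0,R/4):M(z)\geq c_1\theta\}$ has at least $c_1\theta R^2$ points.
By~\eqref{eq-mass},
$\sum_{x\in S}\sum_{z\in B(x,4\rho)}\mu(z)\leq C\rho^2$. So we can choose
$x\in S$ such that $\Lambda=B(x,4\rho)$ satisfies
\[
\sum_{z\in\Lambda}\mu(z)\leq\frac{C\rho^2}{\theta R^2}=CR^{-0.159}.
\]
By (R1), it follows that
\begin{equation}\label{eq-error}
\sum_{z\in\Lambda}G_\Lambda(y,z)\mu(z)\leq R^{-0.15}
\qquad\text{for all }y\in\Lambda.
\end{equation}

Let $h(y)=\mathbf E_yM(X_{\tau_\Lambda})$. By~\eqref{eq-stopping}
and~\eqref{eq-error}, we have $h-R^{-0.15}\leq M\leq h$ on $\Lambda$. In
particular $h(x)\geq c_1\theta$, so (R2) gives $M\geq c\,\theta$ on
$B(x,2\rho)$. This ball is therefore contained in $V$. It does not contain $w$,
since $\Lambda\subset B(x_0,R/2)$.

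Let $y\in B(x,\rho)$. Lemma~\ref{lem-move} gives
$D_y(y)\geq M(y)-1/k\geq c\,\theta$. Apply~\eqref{eq-stopping} to $D_y$ in
$\Lambda\setminus\{y\}$. By the second part of Lemma~\ref{lem-move}
and~\eqref{eq-error},
\[
D_y(x)\geq D_y(y)\,
\mathbf P_x(\text{the walk hits $y$ before leaving $\Lambda$})-R^{-0.15}.
\]
Since $B(y,2\rho)\subset\Lambda$, the probability is at least $c/\log R$ by
(R3).
\end{proof}

We fix this site $x$, add $T$ particles there, and write
$(u,\sigma)=(u_{T\delta_x},\eta_{T\delta_x})$. For $z\in B(x,2\rho)$, define
\[
p(z)=\EE\Big[\one_{\{1\leq u(z)\leq N,\ u(w)<N,\ \sigma(z)=1\}}\,
\kappa(\sigma,z)\Big].
\]
We will prove the two bounds
\begin{equation}\label{eq-both}
\rho^2R^{-0.205}\ \leq\ \sum_{z\in B(x,2\rho)}p(z)\ \leq\ C\rho N^{3/2}.
\end{equation}
Together they give $R^{0.87}=\rho\leq CR^{0.205+0.645}=CR^{0.85}$. This is false
for $R$ large enough, so the proposition follows from~\eqref{eq-both}.

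\subsection{Few bits are pivotal}

We prove the upper bound in~\eqref{eq-both}. The variable $f=\min(u(w),N)$ is
nonincreasing in each bit. Let $f^{z,i}$ be its value when $\xi_{z,i}$ is set to
$0$. Conditioning on everything except this bit, we get
\[
-\Cov(f,\xi_{z,i})=(1-q)\,\EE\big[\xi_{z,i}\,(f^{z,i}-f)\big].
\]
Suppose that $u(z)=i\geq1$ and $\sigma(z)=1$. Then $\xi_{z,i}=1$, and setting
this bit to $0$ amounts to kicking $z$ at the end. If $u(w)<N$ and this kick
causes a visit to $w$, then $f^{z,i}-f\geq1$. Therefore, with
$Y=\sum_{z\in B(x,2\rho)}\sum_{i=1}^N\xi_{z,i}$,
\[
(1-q)\sum_{z\in B(x,2\rho)}p(z)\leq-\Cov(f,Y)
\leq N\sqrt{\operatorname{Var}Y}\leq C\rho N^{3/2}.
\]

\subsection{Many bits are pivotal}

We now prove the lower bound in~\eqref{eq-both}. Fix $y\in B(x,\rho)$, and write
$B_y=B(y,3\ell)$ and $K'=K/(2\log R)$. We will show that
\begin{equation}\label{eq-local}
\sum_{z\in B_y}p(z)\geq\frac{R^{-0.204}}{\log R}.
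\end{equation}
This suffices. Indeed, there are at least $c\rho^2$ choices of $y$, each $B_y$
is contained in $B(x,2\rho)$, and each site belongs to at most $C\log^4R$ of the
balls $B_y$.

Write $(u_{t,j},\eta_{t,j})$ for $(u_m,\eta_m)$ when $m=t\delta_x+j\delta_y$.

\medskip\noindent
\emph{Step 1: the site $y$ is visited many times.}
Add particles at $x$ one at a time. For $t\geq T$, let $E_t$ be the event that
the $t$-th avalanche visits $y$, but fewer than $K$ of the avalanches
$t-T+1,\dots,t$ do so. At most $K$ of the events $E_T,\dots,E_{2T-1}$ can occur,
and they have the same probability. So $\PP(E_T)\leq K/T$. By stationarity, the
event
\[
A=\big\{u_{T,0}(y)\geq K,\ u_{T,k}(w)>u_{T,0}(w)\big\}
\]
therefore satisfies
\begin{equation}\label{eq-A}
\PP(A)\geq D_y(x)-\frac KT\geq\frac{cR^{-0.101}}{\log R}.
\end{equation}

\medskip\noindent
\emph{Step 2: from $k$ particles at $y$ to a single one.}
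One of the $k$ particles causes a visit to $w$. We use the Abelian property to
add the particles which precede it \emph{before} those at $x$, so that they are
absorbed in the stationary initial state. Step~1 ensures that the particles at
$x$ still cause many visits near $y$ after this reordering.

Consider the following four events.
\begin{enumerate}
\item[(a)] The conclusion of Lemma~\ref{lem-spread} fails.
\item[(b)] We have $u_{0,k}(z)\geq K'$ for some $z\in B_y$.
\item[(c)] We have $u_{T,k}(z)\geq N$ for some $z\in B_y\cup\{w\}$.
\item[(d)] We have $\eta_{T,j}\equiv1$ on $B(y,\ell)$ for some $0\leq j<k$.
\end{enumerate}
By Lemmas~\ref{lem-spread}, \ref{lem-tail} and~\ref{lem-empty}, their total
probability is at most
\[
\frac1R+\frac{C\ell^2k\log R}{K'}+\frac{C\ell^2(T+k)\log R}{N}+\frac{k}{\sqrt R}
\leq R^{-0.107}.
\]
By~\eqref{eq-A}, with probability at least $R^{-0.102}$ the event $A$ occurs and
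none of (a)--(d) does.

Call a pair $(v,\omega)\in\N^V\times\{0,1\}^V$ \emph{good} if
\[
K'\leq v<N\text{ on }B_y,\qquad v(w)<N,\qquad
\omega\text{ has an empty site in }B(y,\ell).
\]
On the event just described, we have
$u_{T,j}-u_{0,j}\geq u_{T,0}-u_{0,k}\geq K'$ on $B_y$, for every $j<k$. Hence
all the pairs $(u_{T,j}-u_{0,j},\eta_{T,j})$ with $j<k$ are good. Moreover,
$u_{T,j+1}(w)>u_{T,j}(w)$ for some $j<k$.

Each of these pairs is determined by $\eta$ and the instructions used by
$u_{T,j}$. By the Abelian property and the stationarity of $\eta_{0,j}$, it has
the same law as $(u,\sigma)$. A union bound over $j$ gives
\[
R^{-0.102}\leq k\,\EE\big[\one_{\{(u,\sigma)\text{ good}\}}\,a(\sigma,y)\big].
\]
Lemma~\ref{lem-kick} then yields
\begin{equation}\label{eq-empty-kick}
\sum_{z\in B_y}
\EE\big[\one_{\{(u,\sigma)\text{ good},\ \sigma(z)=0\}}\,
\kappa(\sigma+\delta_z,z)\big]\geq\frac{cR^{-0.204}}{\log^2\ell}.
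\end{equation}

\medskip\noindent
\emph{Step 3: filling the empty site.}
Fix $z\in B_y$ and let
\[
(u',\sigma')=\big(u_{T\delta_x+\delta_z}-u_{\delta_z},\
\eta_{T\delta_x+\delta_z}\big).
\]
Adding the particle at $z$ first, we see that $(u',\sigma')$ has the same law as
$(u,\sigma)$. So $p(z)$ may be computed with $(u',\sigma')$.

Now add this particle last. Given that $(u,\sigma)$ is good and $\sigma(z)=0$,
it falls asleep at once with conditional probability $q$. In that case
$\sigma'=\sigma+\delta_z$ and $u'=u+\delta_z-u_{\delta_z}$. If also
$u_{\delta_z}(z)<K'$, then $1\leq u'(z)\leq N$ and $u'(w)<N$. Thus
\[
p(z)\geq q\,\EE\big[\one_{\{(u,\sigma)\text{ good},\ \sigma(z)=0\}}\,
\kappa(\sigma+\delta_z,z)\big]-\PP\big(u_{\delta_z}(z)\geq K'\big).
\]
By Lemma~\ref{lem-tail}, the sum over $z\in B_y$ of the last probability is at
most $C\ell^2(\log R)/K'\leq R^{-0.209}$. Together with~\eqref{eq-empty-kick},
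this proves~\eqref{eq-local}, and completes the proof of
Proposition~\ref{prop-core}. \qed

\section{Proofs of Theorem~\ref{thm-main} and Corollary~\ref{cor}}
\label{sec-end}

\subsection{The upper bounds}

We show that $\Theta(r)\leq r^{-1/10}$ for all $r\geq r_0$, where $r_0$ depends
only on $\lambda$. Suppose that this fails. Since $\Theta$ vanishes beyond the
diameter of $V$, there is $r\geq r_0$ at which the inequality fails, while it
holds on $[2r,\infty)$. Every $R\in[r/4,r]$ then satisfies $R^{10}\geq2r$, and
hence $\Theta(R^{10})\leq1/R$. By Proposition~\ref{prop-core},
\begin{equation}\label{eq-two-point}
\PP(w\in W^x)\leq(r/4)^{-0.101}\qquad\text{whenever }r/4\leq|w-x|\leq r.
\end{equation}

Fix $x\in V$. Let $n=\lceil\log^3r\rceil$, $s=\lfloor r/n\rfloor$ and
\[
\Gamma=\{w\in s\Z^2:\ r/4\leq|w-x|<r\}.
\]
This set has at most $Cn^2$ points. For each integer $0\leq i\leq n/20$,
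consider the first time at which a walk from $x$ leaves $B(x,r/2+5si)$. It is
then within distance $s$ of some $w\in\Gamma$, and
\[
B(w,2s)\subset B\big(x,r/2+5s(i+1)\big)\subset B(x,r).
\]
By (R3) and the strong Markov property, the walk leaves $B(x,r)$ before hitting
$\Gamma$ with probability at most $(1-c/\log r)^{n/20}\leq1/r$.
Now~\eqref{eq-avoid} and~\eqref{eq-two-point} give
\[
\PP\big(\rad(x)\geq r\big)\leq\frac1r+\sum_{w\in\Gamma}\PP(w\in W^x)
\leq\frac1r+Cr^{-0.101}\log^6r\leq r^{-1/10},
\]
if $r_0$ is large enough. This contradicts the choice of $r$, and proves the
first bound in~\eqref{eq-upper}.

For the size, sum~\eqref{eq-green} over $z\in U=B(x,t)$ and use (R1). For $t$
large enough we get
\[
\PP\big(\size(x)\geq r\big)\leq\Theta(t)+\frac{Ct^2}{r}.
\]
The choice $t=r^{10/21}$ gives the bound $Cr^{-1/21}$. Finally,
$\area(x)\leq\size(x)$.

\subsection{The lower bounds}

We use a counting argument, like the one for the interval in~\cite{HJJM}.
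Suppose that $B(x,r+1)\subset V$, and add $|B(x,r)|+1$ particles at $x$, one at
a time. A stable configuration has at most $|B(x,r)|$ particles in $B(x,r)$. So
some particle jumps out of this ball, and it lands in $V$. By stationarity,
\[
\PP\big(\rad(x)\geq r\big)\geq\frac1{|B(x,r)|+1}\geq cr^{-2}.
\]
The set $W^x$ is connected and contains $x$, so
$\size(x)\geq\area(x)\geq\rad(x)$. This completes the proof of
Theorem~\ref{thm-main}. \qed

\subsection{Proof of Corollary~\ref{cor}}

In the square, at most $4L$ sites are at distance exactly $j$ from the
complement. An avalanche started at such a site expels a particle only if its
radius is at least $j-1$. The probability in (i) is thus at most
$CL^{-1}\sum_{j\leq L}j^{-1/10}\leq CL^{-1/10}$.

For (ii), suppose that $B(0,r+1)\subset V$. The conditional probability of
$\{\rad(0)<r\}$ given $\eta$ depends only on the restriction of $\eta$ to
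$B(0,r)$, and it is the same in $V$ as in $\Z^2$. So both bounds on the radius
pass to any weak limit. Letting $r\to\infty$ shows that the avalanche is almost
surely finite. \qed

\appendix
\section{Appendix: proof of Lemma~\ref{lem-full}}\label{sec-appendix}

By exact sampling, $\pi_B(\eta\equiv1)$ is the probability that no particle
leaves $B$ when we stabilise the configuration with one active particle per
site. As in the work of Forien and Gaudilli\`ere~\cite{FG}, we move the
particles along loops.

At each step, choose an active particle with minimal second coordinate, and call
$x$ its site. With probability $q$ it falls asleep. Otherwise it jumps, and we
keep moving it until it returns to $x$ or leaves $B$. It cannot fall asleep on
the way, since all other sites are occupied, and it wakes every sleeping
particle that it meets. We stop when a particle has left or when all particles
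are asleep. Until then, each step ends with one particle per site.

Let $h$ be a large integer. Given that the particle jumps, its walk, continued
in $\Z^2$, hits $x-(0,h)$ before returning to $x$ with probability at least
$c/\log^2h$, by (R3). All particles in the rows below $x$ are asleep. So on this
event the particle either leaves $B$ or wakes at least $h$ particles.

Let $A_t$ be the number of active particles after $t$ steps. Let
$Y_t=e^{-A_t/h}$ if no particle has left, and $Y_t=0$ otherwise. Before the
procedure stops, the conditional expectation of $Y_{t+1}/Y_t$ given the past is
at most
\[
q\,e^{1/h}+(1-q)\Big(1-\frac{c\,(1-e^{-1})}{\log^2h}\Big).
\]
This is at most $1$ for a suitable $h$ depending only on $\lambda$. The stopped
process $(Y_t)$ is then a bounded supermartingale. Its final value is $1$ if no
particle leaves, so this event has probability at most $Y_0=e^{-|B|/h}$. \qed

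\end{document}
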